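\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\al}{\alpha}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ta}{\theta}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\ft}{\widehat}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[The cubic NLW below the Gibbs regularity]
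{Probabilistic local well-posedness of the three-dimensional cubic wave equation below the Gibbs regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cubic nonlinear wave equation on $\T^3$ with Gaussian initial data of Sobolev regularity just below $\al-\frac32$. Oh, Pocovnicu, and Tzvetkov proved almost sure local well-posedness of the renormalized equation for $\al>\frac54$, and later works reached $\al=1$, the regularity of the Gibbs measure. We prove almost sure local well-posedness for $\frac78<\al\le1$, with a deterministic, time-dependent mass renormalization. The solution is the sum of its full renormalized Picard series. We estimate the terms of bounded size in physical space, and we reduce all the other terms to these by cutting the corresponding trees.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}
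This paper concerns the defocusing cubic nonlinear wave equation (NLW)
\begin{equation}\label{NLW}
\dt^2u-\Delta u+u^3=0
\end{equation}
for a real-valued function $u$ on $\R\times\T^3$, $\T^3=(\R/2\pi\Z)^3$, with the random initial data
\begin{equation}\label{data}
u_0^\omega=\sum_{n\in\Z^3}\frac{g_n(\omega)}{\jb n^{\al}}e^{in\cdot x},
\qquad
u_1^\omega=\sum_{n\in\Z^3}\frac{h_n(\omega)}{\jb n^{\al-1}}e^{in\cdot x}.
\end{equation}
Here $\jb n=(1+|n|^2)^{1/2}$, and $g_n,h_n$ are standard complex Gaussian random variables on a probability space $(\Omega,\mathcal F,P)$, independent apart from the relations $g_{-n}=\overline{g_n}$, $h_{-n}=\overline{h_n}$. The pair \eqref{data} lies almost surely in $\HH^s=H^s(\T^3)\times H^{s-1}(\T^3)$ if and only if $s<\al-\frac32$. We write $(u^\omega_{0,N},u^\omega_{1,N})$ for its truncation to the frequencies $|n|\le N$. The solutions of the linear wave equation with the full and the truncated data are denoted by $z$ and $z_{\le N}$.

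For $\al>\frac32$, Burq and Tzvetkov \cite{BT} showed that \eqref{NLW} is almost surely globally well-posed. For $\al\le\frac32$, the variance $\sigma_N=\sum_{|n|\le N}\jb n^{-2\al}$ diverges, and one studies instead the renormalized problem
\begin{equation}\label{NLWN}
\begin{cases}
\dt^2u_N-\Delta u_N+u_N^3-\al_Nu_N=0,\\
(u_N,\dt u_N)|_{t=0}=(u^\omega_{0,N},u^\omega_{1,N})+(w_0,w_1).
\end{cases}
\end{equation}
If $\al_N$ is a constant or a continuous function of $t$, then \eqref{NLWN} is globally well-posed in $\HH^1$, by the energy method. Our starting point is the following result.

\begin{maintheorem}[Oh, Pocovnicu, Tzvetkov \cite{OPT}]\label{THM:OPT}
Let $\frac54<\al\le\frac32$, $s<\al-\frac32$, and $(w_0,w_1)=0$. For suitable constants $\al_N\to\infty$ and all small $T>0$, the solutions of \eqref{NLWN} converge in $C([-T,T];H^s(\T^3))$ outside an event of probability at most $C\exp(-c/T^\kappa)$.
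\end{maintheorem}

Oh, Wang, and Zine \cite{OWZ}, building on Bringmann's work \cite{Bring} on the Hartree nonlinearity, lowered the threshold to $\al>1$. (Their theorem is stated for a stochastic forcing, and they note that the proof applies to \eqref{data}.) The value $\al=1$ corresponds to the Gibbs measure. It was reached by Bringmann, Deng, Nahmod, and Yue \cite{BDNY}, who constructed global dynamics for Gibbs distributed data and proved the invariance of the measure. The probabilistic scaling of \cite{DNY} is critical at $\al=\frac34$, but we are not aware of any well-posedness result for $\al<1$. We prove the following statement.

\begin{maintheorem}\label{THM:main}
Let $\frac78<\al\le1$. There exist deterministic continuous functions $\al_N(t)$, $N\in\N$, with $\al_N(t)/(3\sigma_N)\to1$ uniformly on $[-1,1]$, for which the following holds. Given $R>0$, there are $T_0,C,c,\kappa,\delta>0$ and, for each $T\in(0,T_0]$, an event $\Omega_T$ with
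\[
P(\Omega\setminus\Omega_T)\le C\exp(-c/T^\kappa),
\]
such that for all $\omega\in\Omega_T$ and all $\|(w_0,w_1)\|_{\HH^4}\le R$, the whole sequence $\{u_N\}_{N\in\N}$ of solutions to \eqref{NLWN} converges to a limit $u$ in $C([-T,T];H^s(\T^3))$, for every $s<\al-\frac32$. Moreover,
\begin{equation}\label{rate}
\|(u_N-z_{\le N})-(u-z)\|_{C([-T,T];H^{-1/2})}\le CN^{-\delta},
\end{equation}
and $u-z\in C([-T,T];H^{-1/2}(\T^3))$ is a Lipschitz function of $(w_0,w_1)$.
\end{maintheorem}

In terms of the regularity of the data, the threshold moves from $-\frac14$ in \cite{OPT} and $-\frac12$ in \cite{OWZ,BDNY} to $-\frac58$. As in Theorem~\ref{THM:OPT}, the data are truncated sharply and the nonlinearity is not truncated. The limit is given by the absolutely convergent series \eqref{limit} below. For each $t$, we have $z(t)\notin H^{-1/2}$ almost surely, so the nonlinear part of $u$ is smoother than the linear part.

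\begin{remark}
Unlike in Theorem~\ref{THM:OPT}, our $\al_N$ depends on time. It is given by the finite formula \eqref{alphaN}. Time-dependent renormalizations also occur in \cite[Remark~1.2]{OPT} and \cite{OWZ}. Here the reason is that the law of \eqref{data} is not invariant: formally, the sextic terms of $\E[u_N(t,x)^2]$ have size $|t|N^{6-6\al}$. For $\al=1$, a cancellation between such terms was found in \cite{BDNY}. We do not expect it to persist for $\al<1$, but we do not prove that the time dependence is necessary. Theorem~\ref{THM:main} is local in time and does not address Gibbs distributed data.
\end{remark}

\begin{remark}
Multiply the random data by $\lambda\in[0,1]$, and scale each term of \eqref{alphaN} according to its homogeneity. Each term of our series is then multiplied by a nonnegative power of $\lambda$, so the series converges uniformly in $\lambda$ and $N$. In particular, if $\lambda=\lambda_N\to0$, then $u_N$ tends to the classical solution of \eqref{NLW} with data $(w_0,w_1)$. This is the stability property proposed in \cite{OT}.
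\end{remark}

\begin{remark}
The following heuristic, which we neither prove nor use, suggests that $\frac78$ is the limit of mass renormalization. At distance $\rho$ from the light cone, the square of the covariance of $z$ behaves like $\rho^{-(4-4\al)}$. So does the first correction to the propagator (the kernel in Lemma~\ref{LEM:chain}\,(ii) with $j=1$), with a fixed sign. Their product occurs in a term of degree nine. For $\al\le\frac78$ it fails to be integrable along the whole cone, and a local counterterm cannot remove such a divergence. See \cite{OT} for other equations whose solution theory breaks down before the probabilistic scaling threshold.
\end{remark}

\subsection{Outline of the proof of Theorem \ref{THM:main}}
Write $X=(t,x)$, and let $G(X)=\frac{\delta(t-|x|)}{4\pi|x|}$ be the forward fundamental solution of the wave equation. We work with $t\ge0$ and extend all fields by zero to $t<0$. Set
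\begin{equation}\label{betaN}
\beta_N=\int_{t\le1}G(X)\bigg(\int_{|\xi|\le N}\frac{\cos(t|\xi|)}{\jb\xi^{2\al}}e^{i\xi\cdot x}d\xi\bigg)^2dX.
\end{equation}
Starting from $u_N^{(-1)}=0$ and $u_N^{(0)}=z_{\le N}$, define for $k\geq 1$
\begin{equation}\label{rec}
u_N^{(k)}=-G*\bigg[\sum_{\substack{k_1+k_2+k_3=k-1\\k_i\ge0}}\big(u_N^{(k_1)}u_N^{(k_2)}-3m_N^{k_1,k_2}\big)u_N^{(k_3)}+18\beta_Nu_N^{(k-2)}\bigg],
\end{equation}
where $m_N^{k_1,k_2}=\ind_{k_1+k_2\le12}\,\E[u_N^{(k_1)}u_N^{(k_2)}]$. By translation invariance, these expectations depend only on $t$. We take
\begin{equation}\label{alphaN}
\al_N(t)=3\sum_{k_1+k_2\le12}m_N^{k_1,k_2}(|t|)-18\beta_N.
\end{equation}
Then $\sum_ku_N^{(k)}$ formally solves \eqref{NLWN} with $(w_0,w_1)=0$. We show that this series converges pathwise, uniformly in $N$. Each $u_N^{(k)}$ is a sum over ternary trees with $k$ vertices, and the argument has two parts.

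First, we bound the second moment of each tree (Proposition~\ref{PROP:moment}). The constant may depend arbitrarily on the size of the tree. What matters is that every leaf gains a power of its frequency, with an exponent that does not depend on the tree. We work in physical space, where $G$ is a positive measure on the light cone. The covariance of $z$ blows up like $\rho^{-(2-2\al)}$ near the cone, but this singularity is odd and is absent on the cone itself. Once the counterterms have been used, all the integrals converge absolutely.

Second, we cut a large tree into pieces of bounded size, along the generations in a residue class modulo a large integer $D$. Each cut costs a fixed power of the frequency of the edge that is cut. For a good choice of the residue class, the total cost is at most the product of all the frequencies to the power $O(1/D)$, and the gains absorb it. Thus trees of bounded size control the whole series. No paracontrolled ansatz, random tensor estimate, or Strichartz estimate is needed.

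Several ingredients come from earlier work. Tree expansions of dispersive equations are used by Christ \cite{Christ} and, with random data, in \cite{DNY,DH}. The constant $\beta_N$ is the analogue of the second renormalization constant of the $\Phi^4_3$ model \cite{Hairer,BDNY}. The behavior of the covariance on the cone is a physical space form of the sine cancellation of \cite{GKO,Bring,BDNY}. The cluster decomposition in Lemma~\ref{LEM:core} follows Weinberg and Hepp \cite{Weinberg,Hepp}; see also \cite{HairerBPHZ}. The choice of the residue class is Baker's shifting technique \cite{Baker} from the theory of graph algorithms.

\subsection{Organization of the paper}
Section~\ref{SEC:tools} collects elementary tools, and Section~\ref{SEC:cov} gives pointwise bounds on the covariance. The trees are introduced in Section~\ref{SEC:trees}, and their second moments are estimated in Section~\ref{SEC:diag}. Section~\ref{SEC:proof} contains the cutting argument and concludes the proof of Theorem~\ref{THM:main}.

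\section{Deterministic and stochastic tools}\label{SEC:tools}

We fix $\al\in(\frac78,1]$ and two exponents
\begin{equation}\label{gamma}
2-2\al<\g<\tfrac14,\qquad \eps=\g-(2-2\al)\in(0,\g].
\end{equation}
Points of $\T^3$ are represented in $[-\pi,\pi]^3$, and $\ft f(t,\xi)$ is the spatial Fourier coefficient of $f$. We set
\[
\rho(X)=\big||t|-|x|\big|,\qquad\Gamma=\{t\ge|x|\}.
\]
All fields are considered for $0\le t\le1$, and all kernels are restricted to $|t|\le1$. A kernel supported in $\Gamma$ then lives in $\{|x|\le1\}$ and may be viewed on $\R^3$ or on $\T^3$.

\subsection{The wave propagator}
The spatial Fourier transform of $G$ is $g(t,\xi)=\ind_{t>0}\sin(t|\xi|)/|\xi|$. For $t\le1$, $\xi\in\R^3$, and $Y=(t',y)\in\Gamma$, we have
\begin{equation}\label{mult}
|g(t,\xi)|\les\jb\xi^{-1},\qquad
|g(t-t',\xi)e^{-i\xi\cdot y}-g(t,\xi)|\les\min(|Y|,\jb\xi^{-1}).
\end{equation}
The convolution powers of $G$ are the Riesz kernels \cite{Riesz}:
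\begin{equation}\label{riesz}
G^{*(j+1)}=c_j(t^2-|x|^2)^{j-1}\ind_\Gamma,\qquad j\ge1.
\end{equation}
Fix a smooth function $\phi\ge0$ on $\R^4$ with integral one, radial in $x$, and supported in $\{|x|\le t\le1\}$. Put $\phi_M=M^4\phi(M\,\cdot)$ for $M\ge1$. The $G$-measure of a ball of radius $2/M$ centered at $X$ is $O(M^{-3}|x|^{-1})$. Hence
\begin{equation}\label{moll}
0\le G*\phi_M\les|x|^{-1}M\,\ind_{0\le t-|x|\le2/M}.
\end{equation}

\subsection{Bipolar coordinates and convolutions}
For $p,a\in\R^3$ with $d=|p-a|>0$, we have
\begin{equation}\label{bipolar}
\int_{\R^3}F(|y-p|,|y-a|)\,dy=\frac{2\pi}d\iint_{|r-r'|\le d\le r+r'}F(r,r')\,rr'\,dr\,dr'.
\end{equation}
We use this formula for upper bounds on $\T^3$ with $|y-p|\le1$. There one sums over the boundedly many relevant lifts of $a$, for each of which $d$ is at least the distance from $p$ to $a$ in $\T^3$.

\begin{lemma}\label{LEM:cone}
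For $f\ge0$ on $\R$, we have
\[
\Big[G*\big(|x|^{-1}f(t\pm|x|)\big)\Big](t,x)\les\sup_{J}\frac1{|J|}\int_Jf,
\]
where $J$ ranges over the intervals of length $2|x|$.
\end{lemma}

\begin{proof}
By \eqref{bipolar}, we need to bound $d^{-1}\iint f(t-r\pm r')\,dr\,dr'$ over $|r-r'|\le d$, $0\le r+r'\les1$, where $|x|\le d\les1$. In the variables $r-r'$ and $r+r'$, this is bounded by a constant times an average of $f$ over an interval of length at least $2|x|$.
\end{proof}

We also recall that on $\T^3$, for $0\le a,a'<3$,
\begin{equation}\label{conv}
|x|^{-a}*|x|^{-a'}\les
\begin{cases}|x|^{3-a-a'}&\text{if }a+a'>3,\\1&\text{if }a+a'<3.\end{cases}
\end{equation}

\subsection{On radial sums}
Let $S_1=\{|\xi|\le1\}$. For an integer $b\ge2$, let $S_b=\{b^-<|\xi|\le b\}$, where $b^-$ is the largest power of two smaller than $b$. Set
\[
B_\infty=\{1,2,4,\dots\},\qquad B_N=\{b\in B_\infty:b<N\}\cup\{N\}.
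\]
The shells $S_b$, $b\in B_N$, partition $\{|\xi|\le N\}$. For $F\in C_c^\infty((0,\infty))$, the Poisson summation formula reads
\begin{equation}\label{poisson}
\sum_{n\in\Z^3}F(|n|)e^{in\cdot x}=\sum_{m\in\Z^3}\frac{4\pi}{|x+2\pi m|}\int_0^\infty F(k)\,k\sin(k|x+2\pi m|)\,dk.
\end{equation}
We will use the classical lattice point estimate \cite{Hlawka}
\begin{equation}\label{lattice}
\#\{n\in\Z^3:|n|\le r\}=\tfrac{4\pi}3r^3+O(r^{3/2}),\qquad r\ge1.
\end{equation}

\begin{lemma}\label{LEM:radial}
Let $F$ be smooth, with $|F^{(i)}|\le1$ on $[\frac b2-1,b+1]$ for $0\le i\le3$. Then
\[
\Big|\sum_{n\in S_b}F(|n|)e^{in\cdot x}\Big|\les b^3\jb{b|x|}^{-1}.
\]
\end{lemma}

\begin{proof}
We may assume $b>4$. Smoothing the cutoff to $S_b$ at unit scale changes the sum by $O(b^2)$. In \eqref{poisson}, the term $m=0$ is then $O(b^3\jb{b|x|}^{-1})$. The other terms are $O(b^2|m|^{-4})$, after three integrations by parts.
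\end{proof}

\subsection{Wiener chaos estimate}
If $Y$ is a polynomial of degree at most $k$ in jointly Gaussian random variables, then \cite[Theorem~I.22]{Simon}
\begin{equation}\label{chaos}
\|Y\|_{L^q(\Omega)}\le C_k\,q^{k/2}\|Y\|_{L^2(\Omega)},\qquad q\ge2.
\end{equation}

\section{On the covariance of the random free evolution}\label{SEC:cov}

We have $z_{\le N}=\sum_{b\in B_N}z_b$, with the independent summands
\[
z_b(X)=\sum_{n\in S_b}\jb n^{-\al}\Big(\cos(t|n|)g_n+\jb n\frac{\sin(t|n|)}{|n|}h_n\Big)e^{in\cdot x}.
\]
We compare $C_b(X,X')=\E[z_b(X)z_b(X')]$ with its Euclidean counterpart
\[
C_b^0(X)=\int_{S_b}\jb\xi^{-2\al}\cos(t|\xi|)e^{i\xi\cdot x}d\xi,
\]
and we set
\[
W(X)=|X|^{-1}\big(\rho(X)^{-\g}+|x|^{-\g}\big).
\]

\begin{lemma}\label{LEM:cov}
The following bounds hold uniformly in $b\in\N$.

\textup{(i)} The difference $E_b(X,X')=C_b(X,X')-C_b^0(X-X')$ satisfies $|E_b|\les b^{-\eps}$.

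\textup{(ii)} $|C^0_b(X)|\les b^{-\eps}W(X)$.

\textup{(iii)} If $\rho(X)\le2b^{-2}$, then $|C_b^0(X)|\les b^{-\eps}|X|^{-1-\g}$.
\end{lemma}

\begin{proof}
We may assume $b>4$. Note that $b^{2-2\al}=b^{\g-\eps}$.

(i) A direct computation gives
\[
C_b(X,X')=\sum_{n\in S_b}\jb n^{-2\al}\Big(\cos((t-t')|n|)+\frac{\sin(t|n|)\sin(t'|n|)}{|n|^2}\Big)e^{in\cdot(x-x')}.
\]
The second term contributes $O(b^{1-2\al})$. In the first term and in $C^0_b$, replace the cutoff to $S_b$ by a smooth radial cutoff $\chi$ with transition layers of width $\eta=b^{-1/2}$. By \eqref{lattice}, the error is $O(b^{3/2-2\al})$. Now apply \eqref{poisson}. The term $m=0$ is the smoothed version of $C^0_b$. For $m\ne0$, the phases have derivatives of size $|m|$ in $k$, because $|t-t'|\le1$. Also,
\[
\big\|\partial_k^i\big(\chi(k)k\jb k^{-2\al}\big)\big\|_{L^1}\les b^{1-2\al}\eta^{1-i},\qquad i\ge1.
\]
So the $m$th term is $O(b^{1-2\al}\eta^{1-i}|m|^{-1-i})$. We take $i=1$ for $|m|\le\eta^{-1}$ and $i=3$ otherwise. The sum over $m\neq0$ is $O(b^{1-2\al}\eta^{-1})=O(b^{3/2-2\al})$, and $b^{3/2-2\al}\le b^{-\eps}$.

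(ii) Let $t\ge0$ and $r=|x|$. Then
\[
C_b^0(X)=\frac{2\pi}r\big(I(t+r)-I(t-r)\big),\qquad I(y)=\int_{b^-}^bk\jb k^{-2\al}\sin(yk)\,dk.
\]
The bound $|\sin(yk)|\le|y|k$ and an integration by parts give
\begin{equation}\label{I}
|I(y)|\les b^{\g-\eps}\min\big(b|y|,(b|y|)^{-1}\big)\le b^{-\eps}|y|^{-\g},\qquad|I'(y)|\les b^{\g-\eps}|y|^{-1}.
\end{equation}
This proves (ii) when $r\ge t/2$. When $r<t/2$, it gives
\[
|C^0_b(X)|\les b^{\g-\eps}t^{-1}\min(1,(br)^{-1})\le b^{-\eps}t^{-1}r^{-\g}.
\]

(iii) If $r\ge t/2$, then \eqref{I} gives $|I(t-r)|\les b^{-\eps}$ and $|I(t+r)|\les b^{-\eps}|X|^{-\g}$. If $r<t/2$, then $|X|\les b^{-2}$, and the trivial bound $|C_b^0|\les b^{1+\g-\eps}$ suffices.
\end{proof}

\section{On the renormalized trees}\label{SEC:trees}

\subsection{Definitions}
A \emph{tree} $\tau$ is a finite planar rooted tree made of $|\tau|\ge1$ \emph{vertices}, each with three children, and of $2|\tau|+1$ \emph{leaves}. The subtrees rooted at the three children of $v$ are the \emph{branches} of $v$; a branch may be a single leaf. The subtree rooted at $v$ is $\tau_v$. A tree carries the following labels.
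\begin{itemize}
\item Each leaf is either \emph{Gaussian}, with a label $b\in\N$, or a \emph{plane wave}, with a label $\zeta\in\Z^4$. The Gaussian labels all lie in a common set $B_N$.
\item Each vertex $v$ other than the root has labels $j_v\in\N\cup\{0\}$ and $\mu_v\in\N$, where $\mu_v\ge b^2$ for every Gaussian child $b$ of $v$.
\end{itemize}
We call $\tau$ \emph{standard} if each $\mu_v$ is as small as this condition permits. Products over $b$, $\zeta$, and $v$ run over the Gaussian leaves, the plane wave leaves, and the non-root vertices, respectively. Set
\[
M_v=2^{j_v}\mu_v,\qquad
\varphi_v=\begin{cases}\phi_{M_v}&\text{if }j_v=0,\\\phi_{M_v}-\phi_{M_v/2}&\text{if }j_v\ge1,\end{cases}
\qquad G_v=G*\varphi_v.
\]
For fixed $\mu_v$, the sum of $G_v$ over $j_v$ is $G$. For the root we put $G_v=G$.

Counterterms are attached to two kinds of configurations.
\begin{itemize}
\item A \emph{small pair} at $v$ is a pair of branches of $v$ that have only Gaussian leaves and at most $12$ vertices in total.
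\item A \emph{sunset} $\fs$ at $v$ consists of a child $v'$ of $v$ that is a vertex, the other two children of $v$ being Gaussian leaves $b,b'$, together with a matching of these two leaves with two Gaussian children of $v'$ having the same labels. We call $v$ the upper vertex and $v'$ the lower vertex of $\fs$. The remaining branch of $v'$ is the \emph{input} of $\fs$. We set
\[
\nu_\fs=\ind_{t\le1}\,G_{v'}C^0_bC^0_{b'},\qquad\beta_\fs=\int\nu_\fs(X)\,dX.
\]
\end{itemize}

We now define random fields $F_\tau$ and $V_\tau$ recursively. The \emph{value} of a branch is $z_b$ for a Gaussian leaf, $e^{i\zeta\cdot X}$ for a plane wave, and $\varphi_v*V_{\tau_v}=-G_v*F_{\tau_v}$ for a branch rooted at a vertex $v$. If $U_1,U_2,U_3$ are the values of the branches of the root, then
\begin{equation}\label{F}
F_\tau=U_1U_2U_3-\sum_{\{i,i'\}}\E[U_iU_{i'}]\,U_{i''}+\sum_\fs\beta_\fs U_\fs,\qquad V_\tau=-G*F_\tau.
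\end{equation}
The sums run over the small pairs and the sunsets at the root, $i''$ is the remaining index, and $U_\fs$ is the value of the input of $\fs$.

\subsection{A crude bound and the Picard series}
Let $\|f\|_\A=\sum_\xi\sup_{0\le t\le1}|\ft f(t,\xi)|$. This is an algebra norm.

\begin{lemma}\label{LEM:crude}
We have $|\beta_\fs|\les2^{-j_{v'}}(bb')^3$ and, for $q\ge2$,
\[
\|F_\tau\|_{L^q(\Omega;\A)}\le C(|\tau|)\,q^{|\tau|+\frac12}\prod_bb^3\prod_v2^{-j_v}.
\]
\end{lemma}

\begin{proof}
If $j_v\ge1$, then $\varphi_v$ has mean zero and is supported in $\{|Y|\les2^{-j_v}\}$. By \eqref{mult}, convolution with $G_v$ therefore has norm $O(2^{-j_v})$ on $\A$. Next, $\|C^0_bC^0_{b'}\|_{C^1}\les(bb')^3$, and the time marginal of $G$ is $t\,dt$. Hence the function
\[
Y\mapsto\int_{t\le1}G(X-Y)\,C^0_b(X)C^0_{b'}(X)\,dX
\]
is bounded and Lipschitz on $\Gamma$, with constants $O((bb')^3)$. This gives the bound on $\beta_\fs$. Finally, $\|z_b\|_{L^q(\Omega;\A)}\les q^{1/2}b^3$, and the lemma follows from \eqref{F} by induction and H\"older's inequality.
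\end{proof}

Let $w$ be the linear wave with data $(w_0,w_1)$. Multiplying it by a smooth cutoff in time and expanding in a Fourier series, we obtain on $[0,1]\times\T^3$
\begin{equation}\label{w}
w=\sum_{\zeta\in\Z^4}c_\zeta e^{i\zeta\cdot X},\qquad\sum_\zeta\jb\zeta^2|c_\zeta|\les\|(w_0,w_1)\|_{\HH^4}.
\end{equation}
Define $u_{N,w}^{(k)}$ by the recursion \eqref{rec}, starting from $z_{\le N}+w$, and with the same functions $m_N^{k_1,k_2}$ as for $w=0$. Let $\mathcal T_N$ be the set of standard trees with Gaussian labels in $B_N$, and let $c(\tau)=\prod_\zeta c_\zeta$. Then
\begin{equation}\label{expansion}
u_{N,w}^{(k)}=\sum_{\tau\in\mathcal T_N,\ |\tau|=k}c(\tau)V_\tau,\qquad k\ge1.
\end{equation}
Indeed, for fixed $N$ and $k$ the sum converges absolutely by Lemma~\ref{LEM:crude}, and summation over $j_v$ replaces $G_v$ by $G$. By induction, the three terms of \eqref{F} then add up to the three terms of \eqref{rec}. The factor $18$ arises from the three positions of the lower vertex of a sunset and the six matchings.

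The main probabilistic estimate is the following.

\begin{proposition}\label{PROP:moment}
For every tree $\tau$, $t\in[0,1]$, and $\xi\in\Z^3$,
\[
\|\ft V_\tau(t,\xi)\|_{L^2(\Omega)}\le C(|\tau|)\,\jb\xi^{-1}\prod_bb^{-\eps/2}\prod_\zeta\jb\zeta^{1/2}.
\]
\end{proposition}

\section{On the second moments of the trees}\label{SEC:diag}

In this section we prove Proposition~\ref{PROP:moment}. Implicit constants may depend on the number of vertices, but not on any label.

\subsection{Graphs}
A \emph{graph} has finitely many vertices. Each vertex has one outgoing slot and three incoming slots, and each slot is empty or holds one end of a line. A \emph{retarded line} goes from the outgoing slot of a vertex to an incoming slot of another vertex, its \emph{parent}. We require the retarded lines to form a forest. A \emph{covariance line} joins two incoming slots. It is a \emph{loop} if they belong to the same vertex. Lines with the same two endpoints are \emph{parallel}, and three parallel lines form a \emph{triple bond}.

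Each line has an \emph{order} in $\N\cup\{0\}$, which determines its kernel:
\begin{equation}\label{table}
\begin{array}{c|c|c}
\text{order}&\text{retarded line}&\text{covariance line}\\\hline
0&|x|^{-1}\psi(t-|x|)&W\\
1&\rho^{-2\g}\ind_\Gamma&|x|^{-3\g}\\
2,\dots,6&\ind_\Gamma&|x|^{-\g}\\
\ge7&\ind_\Gamma&1
\end{array}
\end{equation}
Here $\psi\ge0$ is supported in $[0,\infty)$, satisfies $\|\psi\|_{L^1}\le1$, and may depend on the line. There is one exception to \eqref{table}: \emph{a covariance line of order $0$ parallel to a retarded line of order $0$ has the kernel $|X|^{-1-\g}$.}

We assign a point $X_v\in[0,1]\times\T^3$ to each vertex and evaluate each kernel at the difference of its endpoints (parent minus child for a retarded line). The \emph{value} of the graph is the integral of the product of all the kernels.

Every retarded kernel is bounded by a constant times one of order $0$. Every covariance kernel $Q$ satisfies
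\begin{equation}\label{Q}
Q\les|x|^{-1}\rho^{-\g},\qquad\|Q(\cdot,x)\|_{L^2_t}\les|x|^{-\frac12-\g},\qquad\|Q(\cdot,x)\|_{L^3_t}\les|x|^{-\frac23-\g}.
\end{equation}
For $Q=W$, the last two bounds follow by homogeneity.

\begin{lemma}\label{LEM:core}
The value of a graph without loops and triple bonds is bounded by a constant depending only on $\g$ and the number of vertices.
\end{lemma}

\begin{proof}
Order the vertices so that parents precede their children. We split the domain of integration according to the dyadic numbers $d_{vv'}$ with $d_{vv'}\le|x_v-x_{v'}|<2d_{vv'}$, for all $v\ne v'$. Let $\ell_v$ be the minimum of $d_{vv'}$ over the vertices $v'$ preceding $v$, with $\ell_v=1$ for the first vertex. Given the earlier points, $x_v$ is confined to a ball of radius $O(\ell_v)$.

\smallskip\noindent\emph{Step 1: Integration.}
We assign each line to its later endpoint, and integrate out the vertices from the last to the first. Every kernel contains a factor $|x|^{-1}$, which we replace by the corresponding $d_{vv'}^{-1}$. At most three covariance lines are assigned to a vertex $v$, and by \eqref{Q} each leaves a factor $\rho^{-\g}$. If $v$ has no parent, we integrate these factors in $t_v$, using $3\g<1$, and then obtain $O(\ell_v^3)$ from the integral in $x_v$.

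Suppose that $v$ has a parent $p$, and write $t_v=t_p-|x_v-x_p|-\lambda$. The retarded line provides an integrable weight in $\lambda$. At most one covariance line is parallel to it. If the retarded line has order $0$, this covariance line leaves a factor $O(d_{vp}^{-\g})$, thanks to the exception to \eqref{table}. Otherwise it leaves $\lambda^{-\g}$, and the resulting weight $\lambda^{-3\g}$ is still integrable.

Now fix $\lambda$, and consider a covariance line from $v$ to an earlier vertex $a\ne p$. With $r=|x_v-x_p|$ and $r'=|x_v-x_a|$, we have $\rho(X_v-X_a)=\min_\pm|t_p-t_a-\lambda-r\pm r'|$. Since $r$ ranges over an interval of length $O(\ell_v)$, formula \eqref{bipolar} shows that the admissible $x_v$ with $\rho(X_v-X_a)\le\eta$ have measure
\[
\les\frac{d_{vp}d_{va}}{d_{pa}}\,\ell_v\,\eta=\ell_v^3\,\frac{\eta}{\Lambda},\qquad\text{where }\Lambda=\frac{\ell_v^2\,d_{pa}}{d_{vp}d_{va}}.
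\]
Thus $\int\rho(X_v-X_a)^{-3\g}dx_v\les\ell_v^3\Lambda^{-3\g}$. We combine the lines assigned to $v$ by H\"older's inequality and then integrate in $\lambda$. All these bounds are uniform in the earlier points. The contribution of the family $(d_{vv'})$ is therefore
\begin{equation}\label{sector}
\les\prod_{\text{vertices}}\ell_v^3\prod_{\text{lines }vv'}d_{vv'}^{-1}\prod_{\text{covariance lines}}\Lambda^{-\g},
\end{equation}
where we put $\Lambda=d_{vp}$ if $a=p$, and $\Lambda=1$ if $v$ has no parent.

\smallskip\noindent\emph{Step 2: Clusters.}
For a dyadic number $r\les1$, the \emph{clusters} at scale $r$ are the connected components of the vertex set for the relation $d_{vv'}\le r$. Up to constants, $d_{vv'}$ is the least scale at which $v$ and $v'$ lie in the same cluster, and $\ell_v$ is the least scale at which $v$ is not first in its cluster. So \eqref{sector} is comparable to
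\begin{equation}\label{clusters}
\prod_r\ \prod_{S\text{ cluster at scale }r}2^{-(\deg S-\g\operatorname{cost}S)}.
\end{equation}
Here $\deg S$ is $3(|S|-1)$ minus the number of lines inside $S$, and $\operatorname{cost}S$ is a sum over the covariance lines. A line from $v$ to $a\ne p$ as above contributes
\[
2\cdot\ind_{\{v\in S,\ v\text{ not first in }S\}}+\ind_{\{p,a\in S\}}-\ind_{\{v,p\in S\}}-\ind_{\{v,a\in S\}}.
\]
A line with $a=p$ contributes $\ind_{\{v,p\in S\}}$, and a line assigned to a vertex without a parent contributes nothing. In particular:
\begin{itemize}
\item a line with no endpoint in $S$ costs $0$, and a line inside $S$ costs at most $1$;
\item a line with $v\in S$, $a\notin S$ costs at most $2$, with equality only if $v$ is not first in $S$ and $p\notin S$;
\item a line with $v\notin S$, $a\in S$ costs at most $1$, with equality only if $p\in S$ and $p\neq a$.
\end{itemize}
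Singletons have degree and cost zero. We claim that
\begin{equation}\label{claim}
\deg S\ge1\quad\text{and}\quad\operatorname{cost}S\le4\deg S\qquad\text{if }n=|S|\ge2.
\end{equation}
Let $m\ge1$ be the number of vertices of $S$ with no parent in $S$. Let $q$ be the number of covariance lines inside $S$, and let $f$ be the number of \emph{free} slots, that is, incoming slots of $S$ not used by lines inside $S$. Counting the incoming slots gives $(n-m)+2q+f=3n$. Hence
\[
q=n+\frac{m-f}2,\qquad\deg S=n-3+\frac{m+f}2.
\]
The integer $\deg S$ is positive if $n\ge3$. It is also positive if $n=2$, since there is no triple bond.

If $m=1$, no line costs $2$, so $\operatorname{cost}S\le q+f=\deg S+3\le4\deg S$. If $m\ge2$ and $n\ge3$, then
\[
4\deg S-\operatorname{cost}S\ge4\deg S-q-2f=3n+\tfrac32m+\tfrac12f-12\ge0.
\]
It remains to treat $m=n=2$. Then $\deg S=3-q$, and each of the two vertices has $3-q$ free slots. Lines leaving $S$ from its first vertex cost at most $1$. So $\operatorname{cost}S\le q+3(3-q)$, which suffices for $q\le1$. Let $q=2$. A line leaving from the first vertex has positive cost only if the free slot of the second vertex holds a retarded line. So the lines leaving $S$ cost at most $2$ in total, and $\operatorname{cost}S\le4$. This proves \eqref{claim}.

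If $\min d_{vv'}=2^{-i}$, there is a cluster with at least two vertices at each scale $r\ge2^{-i}$. By \eqref{claim}, the product \eqref{clusters} is then $O(2^{-(1-4\g)i})$. The number of such families $(d_{vv'})$ is polynomial in $i$, and $\g<\frac14$, so the sum over all families converges.
\end{proof}

\subsection{Triple bonds}
A triple bond is \emph{divergent} if it consists of one retarded line and two covariance lines, all of order $0$. Each endpoint of a triple bond has one remaining slot, which we call its outer slot.

\begin{lemma}\label{LEM:triple}
Suppose that a graph has a triple bond that is not divergent. Form a new graph as follows.

\textup{(a)} If an outer slot is empty, delete the corresponding vertex and the three lines of the bond.

\textup{(b)} Otherwise, replace the two vertices, the bond, and the two outer lines by a single line, whose order is one plus the sum of the five orders. The new line is retarded if both outer lines and one line of the bond are retarded. Otherwise it is a covariance line, possibly a loop.

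Then the value of the old graph is at most a constant times the value of the new one.
\end{lemma}

\begin{proof}
Let $\Pi$ be the product of the three kernels of the bond, and let $\bar\Pi(x)=\int\Pi(t,x)\,dt$. The bounds below show that $\Pi$ is integrable, which gives (a). In case (b), integrating out the two vertices yields a kernel bounded by $L*\Pi$, where $L$ is the convolution of the two outer kernels, suitably reflected. We use
\[
(L*\Pi)(t,x)\le\big[(\sup\nolimits_tL)*\bar\Pi\big](x)
\]
together with \eqref{conv}. If the new order is at least $7$, then one of the five lines has order at least $2$.

\smallskip\noindent\emph{Case 1: The bond contains a retarded line.}
The new order is at least $2$. If the retarded line of the bond has positive order, then $\bar\Pi\les|x|^{-2}$, by \eqref{Q} and $4\g<1$. If it has order $0$, then one covariance kernel is $O(|x|^{-1-\g})$ and the other has positive order. Consequently,
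\[
\bar\Pi\les|x|^{-2-4\g},\qquad\text{and}\qquad\bar\Pi\les|x|^{-2-2\g}\ \text{ if a line of the bond has order}\ge2.
\]
The outer line at the parent is retarded. If the other outer line is also retarded, then $L\les\ind_\Gamma$ by \eqref{riesz}. Since $\Pi$ is integrable and supported in $\Gamma$, we get $L*\Pi\les\ind_\Gamma$.

Suppose that the other outer line is a covariance line. Lemma~\ref{LEM:cone} and \eqref{Q} give $L\les|x|^{-\g}$, and hence $L*\Pi\les|x|^{-\g}$. If a line of the bond has order at least $2$, then $L*\Pi\les1$, because $2+3\g<3$. If the outer retarded line has positive order, then both outer kernels are in $L^2$, so $L\les1$. If the outer covariance line has positive order, then $L\les|x|^{-1}*|x|^{-3\g}\les1$. In these two cases we also get $L*\Pi\les1$.

\smallskip\noindent\emph{Case 2: The bond consists of three covariance lines.}
Both outer lines are retarded, and one of them is reflected. Let $k$ be the largest order of an outer line, and $k'$ the largest order in the bond. Lemma~\ref{LEM:cone}, \eqref{Q}, and H\"older's inequality give
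\[
L\les\begin{cases}|x|^{-1}&k=0,\\|x|^{-2\g}&k=1,\\1&k\ge2,\end{cases}
\qquad\qquad
\bar\Pi\les\begin{cases}|x|^{-2-3\g}&k'=0,\\|x|^{-1-5\g}&k'=1,\\|x|^{-1-3\g}&k'\ge2.\end{cases}
\]
Thus $L*\Pi\les|x|^{-3\g}$ in all cases. If $\max(k,k')\ge1$, the two exponents add up to at most $2+5\g<3+\g$, so $L*\Pi\les|x|^{-\g}$. If $\max(k,k')\ge2$, they add up to at most $2+3\g<3$, so $L*\Pi\les1$. These are the bounds required by \eqref{table}.
\end{proof}

\subsection{Chains of renormalized sunsets}
Divergent triple bonds will be combined with the counterterms $\beta_\fs$. For a sunset $\fs$ with upper vertex $v$, we set
\[
\Sigma_\fs=\nu_\fs-\beta_\fs\delta_0,\qquad H_\fs=G_v*\Sigma_\fs.
\]
These kernels are radial in $x$ and supported in $\Gamma$. By \eqref{moll}, we have $\rho\le2/\mu_{v'}$ on the support of $G_{v'}$. Since $\mu_{v'}\ge\max(b,b')^2$, Lemma~\ref{LEM:cov}\,(iii) applies there. As $\int_{t\le r}|G_{v'}|\les r^2$, we obtain
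\begin{equation}\label{nu}
\int_{r\le t\le2r}|\nu_\fs|\,dX\les(bb')^{-\eps}r^{-2\g},\qquad r>0.
\end{equation}

\begin{lemma}\label{LEM:chain}
Let $H$ and $H'$ be convolutions of $j$ and $j'$ kernels of the form $H_\fs$. The following bounds hold, with an additional factor $(bb')^{-\eps}$ on the right-hand side for each sunset involved.

\textup{(i)} The spatial Fourier transform of $H_\fs$ is $O(\jb\xi^{2\g-1})$, uniformly in $t\le1$ and $\xi\in\R^3$.

\textup{(ii)} For any vertex $v$, we have $|H*G_v|\les\rho^{-2\g}\ind_\Gamma$ if $j=1$, and $|H*G_v|\les\ind_\Gamma$ if $j\ge2$.

\textup{(iii)} For any $b\in\N$,
\[
\big|\E\big[(H*z_b)(X)\,(H'*z_b)(X')\big]\big|\les b^{-\eps}\times
\begin{cases}|x-x'|^{-3\g}&j+j'=1,\\|x-x'|^{-\g}&j+j'=2,\\1&j+j'\ge3.\end{cases}
\]
\end{lemma}

\begin{proof}
We omit the factors $(bb')^{-\eps}$, which come from \eqref{nu}.

(i) The mollifiers are bounded in $L^1$. By \eqref{mult} and \eqref{nu}, the Fourier transform of $G*\Sigma_\fs$ is bounded by $C\int\min(|Y|,\jb\xi^{-1})|\nu_\fs(Y)|\,dY\les\jb\xi^{2\g-1}$.

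(ii) We have $\phi_M*(\rho^{-2\g}\ind_\Gamma)\les\rho^{-2\g}\ind_\Gamma$. This is clear where $\rho\ge4/M$, and elsewhere integration in time gives the bound $M^{2\g}$. We may thus discard the mollifiers and consider $\Sigma_{\fs_1}*\dots*\Sigma_{\fs_j}*G^{*(j+1)}$. For $j=1$, by \eqref{riesz}, this equals
\[
c_1\int\big(\ind_\Gamma(X-Y)-\ind_\Gamma(X)\big)\nu_{\fs_1}(Y)\,dY.
\]
The integrand vanishes unless $X\in\Gamma$ and the time component of $Y$ is at least $\rho(X)/2$. So the bound follows from \eqref{nu}.

Let $j\ge2$. After a smooth cutoff in time, which does not affect the region $t\le1$, the function $G^{*(j+1)}$ belongs to $W^{j-1,\infty}(\R^4)$. Its Littlewood--Paley piece at space-time frequency $M$ is therefore $O(M^{1-j})$ in $L^\infty$. On bounded functions with frequencies $O(M)$, convolution with $\Sigma_\fs$ has norm at most $C\int\min(M|Y|,1)|\nu_\fs|\les M^{2\g}$. The dyadic sum of $M^{1-j+2\g j}$ converges, since $\g<\frac14$.

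(iii) Let $a_1(t,|\xi|)e^{i\xi\cdot x}$ and $a_2(t,|\xi|)e^{i\xi\cdot x}$ be the convolutions of $H$ with $\ind_{t>0}\cos(t|\xi|)e^{i\xi\cdot x}$ and $g(t,\xi)e^{i\xi\cdot x}$. Define $a_1',a_2'$ from $H'$ in the same way. By (i),
\[
|a_1(t,k)|+\jb k|a_2(t,k)|\les\jb k^{-j(1-2\g)}.
\]
By finite speed of propagation, the even functions $a_i(t,\cdot)$ are Fourier transforms of distributions supported in $[-1,1]$. They are thus reproduced by convolution with a fixed Schwartz function, and their derivatives in $k$ obey the same bounds. The covariance equals
\[
\sum_{n\in S_b}\jb n^{-2\al}\big(a_1(t,|n|)a_1'(t',|n|)+\jb n^2a_2(t,|n|)a_2'(t',|n|)\big)e^{in\cdot(x-x')}.
\]
Lemma~\ref{LEM:radial} bounds it by $Cb^{-\eps}\,b^{1+\g-(j+j')(1-2\g)}\jb{b|x-x'|}^{-1}$. The second exponent is $3\g$ for $j+j'=1$, is $5\g-1<\g$ for $j+j'=2$, and is negative for $j+j'\ge3$.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:moment}}
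We write $\E|\ft V_\tau(t,\xi)|^2$ using two copies of $\tau$. Each root is joined by the kernel $G$ to a \emph{test function} $e^{\mp i\xi\cdot x}$ at time $t$.

\smallskip\noindent\emph{Step 1: Wick's theorem.}
Let $\mathcal P$ be a pairing of the Gaussian leaves of the two copies in which paired leaves have equal labels. It defines a diagram. Its vertices are those of the two trees, its retarded lines are the edges between vertices, with kernels $-G_v$, and its covariance lines are the pairs of $\mathcal P$, with kernels $C_b$. We say that $\mathcal P$ \emph{contains} a small pair if the leaves of the two branches are paired among themselves. It \emph{contains} a sunset if it includes the matching of that sunset.

A small pair at $v$ occupies the vertex $v$, and a sunset occupies both of its vertices. The small pairs and sunsets contained in a given $\mathcal P$ occupy disjoint sets of vertices. Indeed, a branch with only Gaussian leaves has an odd number of them, so $\mathcal P$ cannot contain two small pairs at one vertex. If $\mathcal P$ contains a sunset, then at each of its vertices, any pair of branches includes a leaf matched outside that pair. Finally, two sunsets contained in $\mathcal P$ that share a vertex must share a leaf, and so they coincide.

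Expand \eqref{F} completely, also inside the expectations. The terms are indexed by the families of small pairs and sunsets that occupy disjoint sets of vertices. By Wick's theorem, each term is a sum over the pairings that contain all the members of the family. Including a small pair in the family changes only the sign of the diagram. Including a sunset replaces $G_{v'}C_bC_{b'}$ by $-\beta_\fs\delta_0$. We now sum over the families for fixed $\mathcal P$. The pairings that contain a small pair cancel. In each remaining diagram, every sunset contained in $\mathcal P$ carries the kernel
\begin{equation}\label{split}
G_{v'}C_bC_{b'}-\beta_\fs\delta_0=\Sigma_\fs+G_{v'}E_bC_{b'}+G_{v'}C_b^0E_{b'}.
\end{equation}
Fix such a pairing, and choose one of the three terms of \eqref{split} for each of its sunsets. A vertex is \emph{ordinary} if it does not belong to a sunset for which $\Sigma_\fs$ was chosen.

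\smallskip\noindent\emph{Step 2: Reduction to a graph.}
The kernels $\Sigma_\fs$ and the adjacent lines form paths. There are no closed cycles, since following the outgoing lines leads to a root. Each path contains at most one covariance line, and each of its ends is an ordinary vertex, a test function, or a plane wave. We integrate out the interior of each path, and only then take absolute values.

Consider a path with $j\ge1$ sunsets whose ends are ordinary vertices. By Lemma~\ref{LEM:chain}\,(ii) and (iii), it is bounded by the kernel of a line of order $j$. A line that joins ordinary vertices directly is bounded by a kernel of order $0$, by \eqref{moll} and Lemma~\ref{LEM:cov}. Here the exception to \eqref{table} follows from parts (i) and (iii) of that lemma and the condition $\mu_v\ge b^2$. The bounded kernels $E_b$ are instead given the order $7$. In all these cases, each pair of $\mathcal P$ involved yields a factor $b^{-\eps}$.

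A path that ends at a test function or a plane wave carries a single spatial frequency. It produces a number, or a bounded function of the ordinary vertex at its other end. We take out the supremum and leave the corresponding slot empty. By \eqref{mult} and Lemma~\ref{LEM:chain}\,(i), the bounds are as follows, apart from the factors $(bb')^{-\eps}$ of the sunsets.
\begin{itemize}
\item From a vertex to a plane wave: $O(1)$.
\item From a test function to a plane wave $\zeta$: $O(\jb\xi^{2\g-1})$, and zero unless $|\xi|\le|\zeta|$. This is $O(\jb\xi^{-1}\jb\zeta^{1/2})$.
\item From a test function to a vertex, without a covariance line: $O(\jb\xi^{-1})$.
\item Through a covariance line $C_b$, with $i\in\{1,2\}$ ends at test functions: at most $C\jb\xi^{i(2\g-1)-2\al}\ind_{S_b}(\xi)\les b^{-\eps}\jb\xi^{-i}$.
\end{itemize}
Every leaf of $\tau$ occurs twice, and every pair of $\mathcal P$ consists of two leaves with the same label. The diagram is therefore bounded by
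\[
C\jb\xi^{-2}\prod_bb^{-\eps}\prod_\zeta\jb\zeta
\]
times the value of a graph, where the products refer to one copy of $\tau$. This graph has no divergent triple bond. Such a bond would be a sunset contained in $\mathcal P$, whereas the last two terms of \eqref{split} have a line of order $7$.

\smallskip\noindent\emph{Step 3: The value of the graph.}
We apply Lemma~\ref{LEM:triple} as long as there is a triple bond. New lines have positive order, so no divergent bond appears, and the process ends with a graph without triple bonds.

By induction, a line of order $k$ stands for a part of the original diagram that has at most $2k$ vertices, contains no root and no plane wave, and is attached to the rest only by its two ends. Suppose that the line is a loop at $v$. Following parents from any vertex of this part leads to $v$, through one of the two slots of the loop. So the part consists of two full branches of $v$, whose leaves are Gaussian and paired among themselves. If $k\le6$, these branches form a small pair contained in $\mathcal P$, which Step 1 excludes.

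Hence every loop has order at least $7$. Its kernel is $1$, and we delete it. Lemma~\ref{LEM:core} now bounds the value of the graph, and Proposition~\ref{PROP:moment} follows.\qed

\section{Proof of Theorem \ref{THM:main}}\label{SEC:proof}

\subsection{Setup}
Fix an integer $p$ such that $\ta=\frac1{p+1}\le\frac\eps{100}$, and set
\[
D=48/\ta,\qquad K=3^{D+14}.
\]
Let $0<T\le1$. For a tree $\tau$ and $\xi\in\Z^3$, we write
\[
Y_\tau(\xi)=\sup_{0\le t\le T}|\ft V_\tau(t,\xi)|,\qquad
\Theta(\tau)=\prod_bb^{-\eps/3}\prod_\zeta\jb\zeta\prod_v2^{-\ta j_v/2}\mu_v^\ta.
\]

\subsection{On the trees of bounded size}

\begin{lemma}\label{LEM:small}
There is an event $\Omega_T$ with $P(\Omega\setminus\Omega_T)\le C\exp(-c/T^\kappa)$ on which
\[
Y_\tau(\xi)\le T^{\ta/2}\jb\xi^{2\ta-1}\Theta(\tau)
\]
for all $\xi\in\Z^3$ and all trees, standard or not, with $|\tau|\le K$.
\end{lemma}

\begin{proof}
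Since $\ft V_\tau(0,\xi)=0$ and $|\dt\ft V_\tau(t,\xi)|\le\|F_\tau\|_\A$, we have
\[
Y_\tau(\xi)^{p+1}\le(p+1)\|F_\tau\|_\A\int_0^T|\ft V_\tau(t,\xi)|^pdt.
\]
Let $q\ge p$. We apply the inequalities of H\"older and Minkowski, followed by Lemma~\ref{LEM:crude}, \eqref{chaos}, and Proposition~\ref{PROP:moment}. As $(1-\ta)\frac\eps2-3\ta\ge\frac\eps3+\ta$, we obtain
\begin{equation}\label{Lq}
\|Y_\tau(\xi)\|_{L^q(\Omega)}\le Cq^{K+1}T^\ta\jb\xi^{\ta-1}\prod_bb^{-\frac\eps3-\ta}\prod_\zeta\jb\zeta^{\frac12}\prod_v2^{-\ta j_v}.
\end{equation}
Let $Z$ be the supremum of $Y_\tau(\xi)/(\jb\xi^{2\ta-1}\Theta(\tau))$ over all $\xi$ and $|\tau|\le K$. By \eqref{Lq}, each of these quotients has $L^q$ norm at most
\[
Cq^{K+1}T^\ta\jb\xi^{-\ta}\prod_bb^{-\ta}\prod_\zeta\jb\zeta^{-\frac12}\prod_v2^{-\ta j_v/2}\mu_v^{-\ta}.
\]
For $q\ge4/\ta$, the $q$th powers are summable over $\xi$ and all the labels. Hence $\|Z\|_{L^q}\le Cq^{K+1}T^\ta$. Chebyshev's inequality, optimized in $q$, gives $P(Z>T^{\ta/2})\le C\exp(-c/T^\kappa)$ with $\kappa=\frac{\ta}{2(K+1)}$.
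\end{proof}

\subsection{On the trees of arbitrary size}
The next step is deterministic.

\begin{proposition}\label{PROP:all}
Let $\ta'=\frac\ta{4K}$. On $\Omega_T$, every standard tree $\tau$ satisfies
\[
Y_\tau(\xi)\le(CT^{\ta'})^{|\tau|}\jb\xi^{-1-\ta}\prod_bb^{-\eps/5}\prod_\zeta\jb\zeta^2\prod_v2^{-\ta j_v/4},
\]
where $C$ is independent of $\tau$, $\xi$, and $T$.
\end{proposition}

\begin{proof}
\emph{Step 1: Marking.}
Given $i\in\Z/D\Z$, we \emph{mark} the non-root vertices $v$ with $|\tau_v|>12$ whose distance to the root is congruent to $i$ or $i+1$ modulo $D$. A vertex is marked for at most two values of $i$. Since $\tau$ is standard, $\prod_v\mu_v\le\prod_bb^2$. We can therefore choose $i$ such that
\begin{equation}\label{shift}
\prod_{v\text{ marked}}M_v^6\le\prod_vM_v^{12/D}\le\prod_v2^{\ta j_v/4}\prod_bb^{\ta/2}.
\end{equation}
The branches of a small pair contain no marked vertex.

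\smallskip\noindent\emph{Step 2: Counterterms that meet a marked vertex.}
Let $V^\circ$ be defined like $V$, except that in \eqref{F} we omit the sunsets whose lower vertex is marked. Expanding the recursion in the omitted terms gives
\begin{equation}\label{contract}
V_\tau=\sum_{\mathcal S}\Big(\prod_{\fs\in\mathcal S}\beta_\fs\Big)V^\circ_{\tau/\mathcal S}.
\end{equation}
Here $\mathcal S$ ranges over the families of vertex-disjoint sunsets with marked lower vertices, of which there are at most $7^{|\tau|}$. To form $\tau/\mathcal S$, we delete the lower vertex and the four matched leaves of each $\fs\in\mathcal S$. We then attach to the upper vertex the input of $\fs$ and two plane waves with $\zeta=0$. All other labels and marks are kept. This upper vertex is occupied by no small pair or sunset of $\tau/\mathcal S$. So the small pairs and sunsets of $\tau/\mathcal S$ are exactly those of $\tau$ that occupy no vertex of $\mathcal S$, as \eqref{contract} requires.

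If $\fs\in\mathcal S$ has lower vertex $v'$, then $bb'\le\mu_{v'}$, and Lemma~\ref{LEM:crude} gives $|\beta_\fs|\les M_{v'}^3$. The deleted labels contribute a factor at least $M_{v'}^{-1}$ to $\Theta(\tau)$.

\smallskip\noindent\emph{Step 3: Cutting.}
We cut $\tau/\mathcal S$ between each remaining marked vertex and its parent. A descending path of $D+14$ vertices in $\tau$ contains, after its first vertex, two consecutive marked vertices. They cannot both be lower vertices of $\mathcal S$, because the sunsets of $\mathcal S$ are disjoint. So the path is cut, and every piece has at most $K$ vertices. Since $|\tau/\mathcal S|\ge|\tau|/2$, there are at least $|\tau|/(2K)$ pieces.

At a cut vertex $v$, the piece above receives the value $\varphi_v*f$, where $f$ is the field $V^\circ$ of the subtree rooted at $v$. By causality, only times in $[0,T]$ matter. Expanding $\ind_{[0,T]}f$ in a Fourier series on $(\R/2\pi\Z)\times\T^3$, we obtain on $[0,T]\times\T^3$
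\begin{equation}\label{cut}
\varphi_v*f=\sum_{\zeta\in\Z^4}a_\zeta e^{i\zeta\cdot X},\qquad\sum_\zeta\jb\zeta|a_\zeta|\les M_v^5\sup_{\xi}\sup_{0\le t\le T}|\ft f(t,\xi)|,
\end{equation}
because the space-time Fourier transform of $\varphi_v$ is $O(\jb{\zeta/M_v}^{-10})$.

In the recursion for $V^\circ$, the value at a cut never appears inside an expectation, and no counterterm removes the vertex $v$. The field $V^\circ$ of the piece above is thus multilinear in these values. When they are plane waves, it equals $V_\pi$, where $\pi$ is the piece with plane wave leaves at the cuts. Lemma~\ref{LEM:small} applies to $\pi$, and \eqref{cut} absorbs the factors $\jb\zeta$ of the new leaves.

We apply this from the lowest pieces upwards, using $\jb\xi^{2\ta-1}\le1$ for all pieces but the top one. The labels of a cut vertex $v$ belong to no piece, and they contribute a factor at least $M_v^{-1}$ to $\Theta(\tau)$. Together with Step 2, each marked vertex costs at most $CM_v^6$. Therefore
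\begin{align*}
Y_\tau(\xi)&\le(CT^{\ta'})^{|\tau|}\jb\xi^{2\ta-1}\Theta(\tau)\prod_{v\text{ marked}}M_v^6\\
&\le(CT^{\ta'})^{|\tau|}\jb\xi^{2\ta-1}\prod_bb^{-\eps/4}\prod_\zeta\jb\zeta\prod_v2^{-\ta j_v/4},
\end{align*}
where we used \eqref{shift}, $\prod_v\mu_v^\ta\le\prod_bb^{2\ta}$, and $\ta\le\eps/100$.

Finally, the spatial frequencies of $V_\tau$ are bounded by the sum of those of its leaves. So $Y_\tau(\xi)=0$ unless
\begin{equation}\label{support}
\jb\xi\le(2|\tau|+2)\prod_bb\prod_\zeta\jb\zeta.
\end{equation}
We use \eqref{support} to the power $3\ta$ to replace $\jb\xi^{2\ta-1}$ by $\jb\xi^{-1-\ta}$. Since $\frac\eps4-3\ta\ge\frac\eps5$, the proposition follows.
\end{proof}

\subsection{End of the proof}
Let $\omega\in\Omega_T$ and $\|(w_0,w_1)\|_{\HH^4}\le R$. There are at most $C^k$ unlabeled trees with $k$ vertices, and $\sum_{b\in B_N}b^{-\eps/10}$ is bounded uniformly in $N\in\N\cup\{\infty\}$. Moreover, $\sum_\xi\jb\xi^{-1}\jb\xi^{-2-2\ta}<\infty$. Proposition~\ref{PROP:all} and \eqref{w} thus give
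\begin{equation}\label{sum}
\sum_{\tau\in\mathcal T_N,\ |\tau|=k}|c(\tau)|\,\|V_\tau\|_{C([0,T];H^{-1/2})}\prod_bb^{\eps/10}\le(C_RT^{\ta'})^k\le2^{-k}
\end{equation}
for all $k\ge1$ and $N\in\N\cup\{\infty\}$, provided that $T\le T_0(R)$.

We claim that for finite $N$ the solution of \eqref{NLWN} is given on $[0,T]$ by
\begin{equation}\label{uN}
u_N=z_{\le N}+w+\sum_{\tau\in\mathcal T_N}c(\tau)V_\tau.
\end{equation}
By \eqref{expansion}, the right-hand side is $\sum_{k\ge0}u^{(k)}_{N,w}$. Suppose first that $w_0$ and $w_1$ are trigonometric polynomials. Then $u_{N,w}^{(k)}$ has spatial frequencies $O_{N,w}(k+1)$, so by \eqref{sum} the series converges absolutely in $C([0,T];H^2)$. This space is an algebra, and we may sum \eqref{rec} over $k$. By \eqref{alphaN}, the result is the Duhamel formulation of \eqref{NLWN}, and \eqref{uN} follows from uniqueness in $\HH^1$. The general case follows by density. Indeed, $u_N$ depends continuously on the data, and the sum in \eqref{uN} is Lipschitz in $(w_0,w_1)$, by multilinearity and the estimates leading to \eqref{sum}.

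We now define
\begin{equation}\label{limit}
u=z+w+\sum_{\tau\in\mathcal T_\infty}c(\tau)V_\tau.
\end{equation}
In the same way, $u-z\in C([0,T];H^{-1/2})$ is Lipschitz in $(w_0,w_1)$. The sets $B_N$ and $B_\infty$ have the same elements below $N$. So a tree that lies in exactly one of $\mathcal T_N$ and $\mathcal T_\infty$ has a label $b\ge N$, and \eqref{sum} gives \eqref{rate} on $[0,T]$, with $\delta=\eps/10$.

After removing a null set from $\Omega_T$, we have $\sum_n\jb n^{2s-2\al}(|g_n|^2+|h_n|^2)<\infty$ for all $s<\al-\frac32$. Hence $z_{\le N}\to z$ in $C([0,T];H^s)$. Since $s<-\frac12$, we conclude that $u_N\to u$ in this space. For negative times we use the symmetry $(t,h_n,w_1)\mapsto(-t,-h_n,-w_1)$, which preserves $\al_N$ and the law of the data, and we intersect the two events.

It remains to determine the size of $\al_N$. For $1\le k\le12$, we sum \eqref{Lq} with $T=1$ over the standard trees with Gaussian leaves, using \eqref{support}. This gives
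\[
\|\ft{u_N^{(k)}}(t,\xi)\|_{L^2(\Omega)}\les\jb\xi^{-1-\ta}\ind_{|\xi|\le25N}.
\]
By translation invariance, $\E[(u_N^{(k)})^2]\les N^{1-2\ta}=o(\sigma_N)$, because $\sigma_N\gtrsim N$. Also, $m_N^{0,0}=\sigma_N+O(1)$. By the Cauchy--Schwarz inequality, all the other $m_N^{k_1,k_2}$ are $o(\sigma_N)$, uniformly on $[0,1]$. On the cone, the inner integral in \eqref{betaN} is $O(\min(\sigma_N,t^{-1-\g}))$, by Lemma~\ref{LEM:cov}\,(iii). Therefore
\[
\beta_N\les\sigma_N^{1/2}\int_0^1t^{1-\frac32(1+\g)}dt\les\sigma_N^{1/2}.
\]
Thus $\al_N(t)/(3\sigma_N)\to1$ uniformly on $[-1,1]$, and Theorem~\ref{THM:main} is proved.\qed

\end{document}
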